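\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ext}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\Ao}{A^\circ}
\newcommand{\Fo}{F^\circ}
\newcommand{\Ho}{H^\circ}
\newcommand{\At}{{\tilde A}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Conformal Yang--Mills connections exist on generic conformal manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal Yang--Mills condition is a conformally invariant equation of order $n-2$ for connections over a manifold of even dimension $n$. We prove an analog for this equation of Taubes' existence theorem for instantons. Let $M$ be a closed oriented manifold with $b_1(M)=0$ and $n\in\{6,8,10,12,14\}$. For an open dense set of conformal structures on $M$, the trivial rank $n$ bundle carries infinitely many irreducible conformal Yang--Mills connections, and every pullback of $TS^n$ of sufficiently large degree carries at least one. No Einstein metric or symmetry is needed. The solutions are necklaces of bubbles strung along a closed geodesic of the conformally invariant metric $|W|\,g$.
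\end{abstract}

\maketitle

\section{Introduction}

Before geometry can be extracted from an equation for connections, one has to know that it has solutions. On a four-manifold the Yang--Mills equation
$$
\ext_A^*F^A=0
$$
depends only on the conformal class. There, solutions come from the instanton of~\cite{BPST}, and from Taubes' theorem that instantons can be grafted onto any closed oriented conformal four-manifold once the charge is large enough~\cite{T1,T2}.

In higher even dimensions, conformal invariance is restored at the price of more derivatives. On a six-manifold the relevant energy is~\cite{GPS}
$$
E[c,A]=\frac12\int_M\Big(|\ext_A^*F|^2+\big\langle(2{\sf J}-4{\sf P}^\sharp)F,F\big\rangle\Big)\,\ext{\rm Vol}(g)\,,
$$
where $g$ is any metric in the conformal class $c$, its Schouten tensor ${\sf P}$ acts on forms as a derivation, and ${\sf J}=\tr{\sf P}$. The general case is as follows.

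\begin{theorem}[from~\cite{GLWZ}]\label{energy}
Let $(M^n,c)$ be a closed conformal manifold with $n\geq6$ even. Extend a connection $A$ to an asymptotically Yang--Mills connection over the formal Poincar\'e--Einstein collar of $(M,c)$. The coefficient $E[c,A]$ of the logarithm in its regulated Yang--Mills energy depends only on $c$ and $A$. For $g\in c$, it is the integral of a universal polynomial of weight $n$ in the covariant derivatives of $F^A$ and of the Riemann tensor, at least quadratic in $F^A$. Its gradient is a non-zero multiple of the current $k[c,A]$ that obstructs a smooth Yang--Mills extension.
\end{theorem}

\noindent
The equation $k[c,A]=0$ is the {\it conformal Yang--Mills condition}. Blitz, Gover, Kopi\'nski and Waldron proved that it holds for Yang--Mills connections over Einstein metrics, and that it holds for the tractor connection exactly when $c$ is obstruction-flat~\cite{BGKW}. Jiang found further symmetric solutions on round spheres and on certain Einstein products~\cite{Jiang}. In the abelian case the condition reduces to the linear theory of Branson and Gover~\cite{BG}. To our knowledge, all non-abelian solutions found so far on closed manifolds require a very special conformal class. Two questions are therefore basic:
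\begin{enumerate}[(i)]
\item Are there irreducible conformal Yang--Mills connections over conformal manifolds with no special structure?
\item If so, how does the conformal geometry determine them?
\end{enumerate}

For $M^n$ closed, connected and oriented, let $V_N$ be the pullback of $TS^n$ by a map $M\to S^n$ of degree $N$. In particular $V_0$ is trivial. Our answer to Question~(i) is this.

\begin{theorem}\label{main}
Let $n\in\{6,8,10,12,14\}$, and let $M^n$ be closed, connected and oriented with $b_1(M)=0$. There is a set of conformal structures on $M$, open and dense in the $C^\infty$ topology, for each of which:
\begin{enumerate}[(a)]
\item $V_N$ carries a smooth conformal Yang--Mills connection with holonomy $SO(n)$ whenever $|N|$ is sufficiently large;
\item the trivial bundle $V_0$ carries infinitely many gauge inequivalent such connections.
\end{enumerate}
\end{theorem}

The generic conditions are explicit. Let $L$ be the linearization of $k$ at the trivial connection; this is the Branson--Gover operator on 1-forms. Call $c$ {\it regular} if $La=0$ only for exact $a$. Where the Weyl tensor $W$ does not vanish, $c$ contains the distinguished metric
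$$
g_W:=|W|_g\;g\,.
$$
Our second result answers Question~(ii) for the solutions we construct.

\begin{theorem}\label{necklace}
Let $n\in\{6,8,10,12,14\}$, and let $(M^n,c)$ be closed, connected, oriented and regular. Let $\gamma\subset\{W\neq0\}$ be a simple, non-degenerate closed geodesic of $g_W$, of length $\ell$. Then for all large $N$ the bundles $V_{\pm N}$, and also $V_0$ if $N$ is even, carry conformal Yang--Mills connections with holonomy $SO(n)$ that consist of $N$ bubbles. Each bubble is modeled on the Levi--Civita connection of the round $S^n$. As $N\to\infty$, the measures $N^{-1}|F|^{n/2}\ext{\rm Vol}$ converge to a positive multiple of $g_W$-arclength on $\gamma$. On $V_{\pm N}$ the bubbles have scales $\ep$ with
\begin{equation}\label{scale}
\log\ep\sim-\,32\pi^4\,\frac{n-1}{16-n}\Big(\frac N\ell\Big)^4 .
\end{equation}
\end{theorem}

Here is the mechanism. Seen from afar, a bubble of scale $\ep$ is a dipole for $L$ of strength $\ep^2$. Two suitably oriented bubbles at distance $r$ attract, with energy a negative multiple of $\ep^4r^{-4}$. Each bubble also has a self-energy, which is a positive multiple of
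$$
(16-n)\,|W|^2\,\ep^4\log(1/\ep)\,.
$$
For $n<16$ the two effects can balance. The necklace is then under tension and follows a geodesic of $g_W$. Our argument does not cover $n\geq16$ or $b_1(M)>0$.

Several ideas are borrowed. Grafting bubbles onto a flat connection is due to Taubes; for Yang--Mills gluing in higher dimensions see~\cite{Brendle}. Using the number of bubbles as the large parameter goes back to Wei and Yan~\cite{WY}; see also~\cite{dPMPP}. Chains without symmetry appear in~\cite{AMPW} for semilinear equations, and in~\cite{BM} for constant mean curvature hypersurfaces. The logarithm is the counterpart of the one in the six-dimensional Yamabe problem~\cite{LP,Ponge}. That regularity is generic when $b_1(M)=0$ is a special case of a conjecture of Branson and Gover, which is the subject of~\cite{CKL}. We claim no novelty for that fact, and include a short proof to be self-contained.

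Section~\ref{bubbles} treats a single bubble, and Section~\ref{gluing} reduces the problem to finite dimensions. Theorems~\ref{necklace} and~\ref{main} are proved in Sections~\ref{stringing} and~\ref{generic}.

\subsection{Conventions}

Put $m=\frac n2-1$. Metrics are Riemannian and $|W|^2=W_{abcd}W^{abcd}$. The matrices $E_{ab}=e_a\otimes e_b-e_b\otimes e_a$, $a<b$, are an orthonormal basis of $\mathfrak{so}(n)$.

We normalize $E$ and $k$ so that $k$ is the gradient of $E$ and the Hessian $H_A$ has leading part $(\ext_A^*\ext_A)^m$. We regard $k$ as a functional $a\mapsto\langle k,a\rangle$ on 1-forms. Thus $k$ and $H_A$ may be computed with any $g\in c$. Gauge invariance gives $\ext_A^*k=0$ and $H_A\ext_A\phi=[k,\phi]$.

If ${\rm Ric}=(n-1)\lambda g$ and $A$ is Yang--Mills with Jacobi operator $\mathcal J$, then by~\cite[Theorem~2.1]{Jiang}
\begin{equation}\label{factor}
H_A=\prod_{i=0}^{m-1}\big(\mathcal J+i(n-3-i)\lambda\big)\,.
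\end{equation}

Near a bubble of scale $\ep$ centered at $x=0$, we put $y=x/\ep$ and $\jy=(1+|y|^2)^{1/2}$, and measure tensors in the metric
$$
\hat g=(\ep^2+|x|^2)^{-1}g\in c\,.
$$
This metric has bounded geometry, with a {\it core} $|y|\leq2$ attached to a long cylindrical {\it neck}. Unless stated otherwise, ${\mathcal O}(f)$ is a bound in $\hat g$ that also holds for covariant derivatives of each fixed order. The notation ${\mathcal O}^*$ allows an extra power of $|\log\ep|$. Since $2m<n$, Hardy's inequality shows that the $H^m$ norm of a 1-form in a fixed smooth metric controls its $H^m$ norm in $\hat g$.

We fix a radial cutoff $\eta$ on $\R^n$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. The letters $\alpha$ and $C$ denote small and large positive constants that may change from line to line.

\section{Bubbles and Dipoles}\label{bubbles}

Write $S^n=\R^n\cup\{\infty\}$. In the stereographic frame that is regular at $\infty$, the Levi--Civita connection is
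$$
\Ao=\frac{|y|^2}{1+|y|^2}\,G\,,\qquad G:=2\sum_{a<b}\frac{y_a\ext y_b-y_b\ext y_a}{|y|^4}\,E_{ab}\,.
$$
The singularity at $y=0$ is only one of gauge. For $|y|\geq1$ we have $G={\mathcal O}(\jy^{-2})$ and $\Ao-G={\mathcal O}(\jy^{-4})$. The connection $\Ao$ is Yang--Mills, hence conformal Yang--Mills~\cite{BGKW}. It is invariant under $O(n)$ acting simultaneously on $y$ and on the fiber. Let $\Fo$ and $\Ho$ be its curvature and Hessian.

Write an infinitesimal similarity of $\R^n$ as $X=X'+X^{\rm rot}$, where $X'$ is a translation plus a dilation and $X^{\rm rot}\in\mathfrak{so}(n)$. The form $\iota_X\Fo$ is ${\mathcal O}(\jy^{-2})$, and conformal invariance gives $\Ho\iota_X\Fo=0$. Rotations act by gauge transformations:
\begin{equation}\label{rot}
\iota_{X^{\rm rot}}\Fo=\ext_{\Ao}\phi_X\,,\qquad\phi_X=\pm X^{\rm rot}+{\mathcal O}(\jy^{-2})\,.
\end{equation}

\begin{lemma}\label{nondeg}
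Every $a\in H^m(S^n)$ can be written as $\ext_{\Ao}\phi+\iota_{X'}\Fo+a'$, where
$$
\|a'\|_{H^m}\leq C\|\Ho a\|_{H^{-m}}\,,\qquad\|\phi\|_{H^{m+1}}+|X'|\leq C\|a\|_{H^m}\,.
$$
If $\ext_{\Ao}\phi+\iota_{X'}\Fo$ vanishes on a ball, then $X'=0$ and $\phi=0$ there.
\end{lemma}

\begin{proof}
We compute the bottom of the spectrum of $\mathcal J$, as in~\cite{BL}. Adjoint-valued 1-forms are sections of $\wedge^1\otimes\wedge^2=\wedge^1\oplus\wedge^3\oplus U$, where $U$ is the Cartan product. The Weitzenb\"ock formula reads
$$
\mathcal J+\ext_{\Ao}\ext_{\Ao}^*=\nabla^*\nabla+(n-1)+\mathcal C\,.
$$
On each summand, $\mathcal C$ is the Casimir of that summand minus those of $\wedge^1$ and $\wedge^2$. It therefore equals $-2(n-2)$, $-4$ and $2$ respectively, and the operator is positive on the last two summands.

On $\wedge^1$, the lowest eigenvalue of $\nabla^*\nabla$ is $1$, with multiplicity $n+1$, and the next is $n-1$. So on coclosed forms $\mathcal J$ is positive, apart from the eigenvalue $4-n$ of multiplicity $n+1$. By Equation~\eqref{factor}, the coclosed kernel of $\Ho$ has dimension $n+1$.

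Suppose $\ext_{\Ao}\phi+\iota_{X'}\Fo=0$ on a ball. Then $X'$ preserves $\tr\Fo\otimes\Fo$, which determines the round metric. So $X'$ is a Killing field of $S^n$, which forces $X'=0$. Then $\phi$ is parallel, so it vanishes by irreducibility. The $\iota_{X'}\Fo$ thus span the kernel modulo gauge, and the estimates follow from ellipticity of $\Ho+(\ext_{\Ao}\ext^*_{\Ao})^m$.
\end{proof}

From now until Section~\ref{generic}, $(M,c)$ is regular and $g\in c$ is fixed. The elliptic operator
$$
\mathcal L:=L+(\ext\ext^*)^m
$$
is then invertible, since $\ext^*\mathcal L=\Delta^m\ext^*$.

Choose $g_p\in c$, smoothly in $p\in M$, with $g_p=g$ and ${\rm Ric}(g_p)=0$ at $p$. An orthonormal frame $R:\R^n\to T_pM$, of either orientation, defines $g_p$-normal coordinates $x$. It also defines a {\it dipole source}
$$
S_R(a):=c_0\sum_{a<b}\big\langle\ext a(Re_a,Re_b),E_{ab}\big\rangle\,.
$$
Let $u_R=\mathcal L^{-1}S_R$, computed with $g_p$, so that $Lu_R=S_R$. The fundamental solution of $\Delta^m$ on $\R^n$ is a positive multiple of $|x|^{-2}$. We may therefore fix $c_0\neq0$ so that $u_R$ has leading term $G(x)$. The parametrix construction gives, componentwise and with derivatives,
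\begin{equation}\label{uexp}
u_R=G+u_2+u_3+u_4+(q_3+q_4)\log|x|+{\mathcal O}\big(|x|^2\log|x|\big)\,.
\end{equation}
The components of $u_j$ and $q_j$ are homogeneous of degree $j-3$ and have parity $(-1)^{j-3}$, and those of $q_j$ are polynomials. The term $u_2$ is linear in $W(p)$. Define
$$
K(R,R'):=S_R(u_{R'})\,,\qquad\beta(p):=S_R(q_4)\,,\qquad\chi(Q):=\tr\wedge^2Q\,.
$$

\begin{lemma}\label{green}
There is a constant $\kappa>0$ such that
\begin{equation}\label{beta}
\beta=\kappa\,\frac{(n-4)(16-n)}{2880}\,|W|^2\,,
\end{equation}
and, for frames at nearby points $p,p'$ at $g$-distance $r$,
\begin{equation}\label{K}
K(R,R')=\kappa\,r^{-4}\chi\big(R^{-1}I\,\Pi R'\big)+{\mathcal O}(r^{-2})\,.
\end{equation}
Here $\Pi$ is parallel transport from $p'$ to $p$, and $I$ is the reflection that reverses the direction of the geodesic joining them. The error estimate persists under differentiation along vector fields tangent to the diagonal.
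\end{lemma}

\begin{proof}
Let $\Gamma$ be the Schwartz kernel of $\ext\mathcal L^{-1}\ext^*$ on 2-forms. It is conformally invariant. The function $K$ is $c_0^2$ times the trace of $\Gamma$ in the frames $R,R'$.

Put $c_*=(4\pi)^{-n/2}/(m-1)!$. On $\R^n$, the kernel of $\Delta^{-m}$ is $4c_*|x|^{-2}$. For a constant 2-form $\varpi$ and $\theta=x/|x|$,
$$
\ext\ext^*\big(|x|^{-2}\varpi\big)=4|x|^{-4}\big(\varpi-2\theta\wedge\iota_\theta\varpi\big)=4|x|^{-4}(\wedge^2I)\varpi\,.
$$
In normal coordinates the first correction has relative order two. This gives Equation~\eqref{K} with $\kappa=16c_0^2c_*$.

The quantity $\beta/c_0^2$ is the coefficient of $\log r$ in $\tr\Gamma$ on the diagonal, and no logarithm occurs in $\Gamma$ at a more singular order. It is therefore a local conformal invariant of weight $-4$, hence a universal multiple of $|W|^2$.

We find the multiple on a Ricci-flat $K3\times T^{n-4}$. There $\mathcal L=\Delta^m$ by Equation~\eqref{factor}. Modulo smoothing operators,
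$$
\ext\mathcal L^{-1}\ext^*=\frac1{(m-1)!}\int_0^1\tau^{m-1}\,\ext\ext^*e^{-\tau\Delta}\,\ext\tau\,.
$$
Comparing non-zero spectra gives
$$
{\rm Tr}_{\wedge^2}\big(\ext\ext^*e^{-\tau\Delta}\big)=-\partial_\tau\big({\rm Tr}_{\wedge^1}e^{-\tau\Delta}-{\rm Tr}_{\wedge^0}e^{-\tau\Delta}\big)\,.
$$
On a Ricci-flat manifold, the coefficients of $(4\pi\tau)^{-n/2}\tau^2$ in the last two traces are $\frac{n-15}{180}\int|W|^2$ and $\frac1{180}\int|W|^2$~\cite{Gilkey}. So the coefficient of $\tau^{-1}$ in the trace of the integrand, including the factor $1/(m-1)!$, is
$$
c_*\Big(\frac n2-2\Big)\frac{n-16}{180}\int|W|^2\,.
$$
A term $\tau^{-1}e^{-r^2/4\tau}$ integrates to $-2\log r+{\mathcal O}(1)$. This gives Equation~\eqref{beta}.
\end{proof}

We now graft one bubble onto the trivial connection. The bundle is trivial away from $p$, and is the bundle of $\Ao$ in the coordinates $y$.

\begin{lemma}\label{one}
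Let $\ep$ be small and $\rho=\ep^{1/4}$. There are connections $A_{R,\ep}$, smooth in $(R,\ep)$, that equal $\Ao+{\mathcal O}(\ep^2)$ for $|x|\leq\rho$ and $\ep^2u_R$ for $|x|\geq2\rho$. They obey $k[A_{R,\ep}]={\mathcal O}(\ep^{2+\alpha})$ and
\begin{equation}\label{self}
E[A_{R,\ep}]=E_0-\tfrac12\ep^4\big(\beta(p)\log\ep+\mu(p)\big)+{\mathcal O}(\ep^{4+\alpha})\,,
\end{equation}
for a constant $E_0$ and a function $\mu\in C^\infty(M)$.
\end{lemma}

\begin{proof}
Take $\Ao$ and $G$ in the variable $y$, noting that $G(y)=\ep^2G(x)$. Set
$$
A^1:=G+\big(1-\eta(y)\big)\big(\ep^2u_R-G\big)+\eta(x/\rho)\,(\Ao-G)\,.
$$
By Equation~\eqref{uexp}, for $|y|\geq1$,
$$
\ep^2u_R-G=\sum_{j=2}^4\ep^jU_j+{\mathcal O}^*(\ep^5\jy^3)\,,\qquad U_j=u_j(y)+q_j(y)\log|\ep y|\,,
$$
where $q_2=0$ and $U_j={\mathcal O}^*(\jy^{j-2})$. The term of order $\ep^j$ in the metric has relative size $\jy^j$.

For $|x|\leq\rho$ we claim that
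\begin{equation}\label{kexp}
k[A^1]=\ep^2k_2+\ep^3k_3+\ep^4k_4+{\mathcal O}^*(\ep^5\jy)\,,\qquad k_j={\mathcal O}^*(\jy^{j-4})\,.
\end{equation}
The term of order zero vanishes because $k[\Ao]=0$. For $|y|\geq2$ we have $Lu_R=0$. So $k[A^1]$ consists of $L(\Ao-G)$ and of terms at least quadratic in $A^1$, and these obey the stated bounds.

The term $k_2$ is linear in $W(p)$ and has no logarithms. The term $k_3$ is odd under $y\mapsto-y$. The only dependence of $k_4$ on $\ep$ is through the summand $\log\ep\cdot\Ho((1-\eta)q_4)$. For $|x|\geq\rho$ we have $k[A^1]={\mathcal O}(\jy^{-4})$, where $\jy$ is read as $\ep^{-1}$ away from $p$.

Next we differentiate the energy in $\ep$. For $|x|\leq\rho$,
$$
\ep\partial_\ep A^1=\dot A^\circ+\ep^2\dot U+{\mathcal O}^*(\ep^3\jy)\,,\qquad\dot A^\circ=-\iota_{y\cdot\partial_y}\Fo=2G+{\mathcal O}(\jy^{-4})\,,
$$
where $\dot U={\mathcal O}(1)$ is independent of $\ep$. Elsewhere $\ep\partial_\ep A^1={\mathcal O}(\jy^{-2})$. Hence
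$$
\ep\partial_\ep E[A^1]=\ep^2\langle k_2,\dot A^\circ\rangle+\ep^3\langle k_3,\dot A^\circ\rangle+\ep^4\big(\langle k_4,\dot A^\circ\rangle+\langle k_2,\dot U\rangle\big)+{\mathcal O}(\ep^{4+\alpha})\,,
$$
and all the pairings are convergent integrals over $\R^n$. The first is an $O(n)$-invariant linear function of $W(p)$, so it vanishes. The second vanishes by parity.

It remains to find the logarithm. Put $\eta_T=\eta(y/T)$ and let $L_0$ be the flat operator. Since $\Ho\dot A^\circ=0$,
$$
\big\langle\Ho((1-\eta)q_4),\dot A^\circ\big\rangle=\lim_{T\to\infty}\int_{T\leq|y|\leq2T}\big\langle q_4,L_0(2\eta_TG)\big\rangle\,.
$$
As a distribution, $L_0(\eta_TG)$ is $S_R$ plus its part in the annulus. It annihilates $q_4$, because $L_0q_4=0$. So the limit is $-2\beta(p)$.

As $\ep\to0$, the energy $E[A^1]$ tends to the energy $E_0$ of $\Ao$ in the metric $\jy^{-2}|\ext y|^2$. Integrating in $\ep$ gives an expansion of the form~\eqref{self} for $A^1$. Changing $R$ at fixed $p$ changes $A^1$ by a gauge transformation, so its coefficients depend only on $p$.

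Finally we remove $k_2$. In the coordinate $z=y/|y|^2$ on $S^n$, it is a current of size $|z|^{3-n}$. It is coclosed because $\ext_A^*k=0$. It annihilates each $\iota_{X'}\Fo$, because there is no non-zero equivariant map from Weyl tensors to $\R\oplus\R^n$. By Lemma~\ref{nondeg} we can solve $\Ho\Theta=-k_2$, with $\Theta$ linear and equivariant in $W(p)$.

The Green kernel on $S^n$ is bounded by a multiple of ${\rm dist}^{-2}$, so $\Theta$ is bounded in the round metric. Interior estimates then give $\Theta={\mathcal O}(\jy^{-1})$. Put
$$
A_{R,\ep}:=A^1+\ep^2\eta(x/\rho)\,\Theta\,.
$$
By Equation~\eqref{kexp}, its current is ${\mathcal O}^*(\ep^{11/4})$. Its energy exceeds that of $A^1$ by $\frac12\ep^4\langle k_2,\Theta\rangle+{\mathcal O}(\ep^{4+\alpha})$, which only changes $\mu$.
\end{proof}

\section{Gluing}\label{gluing}

Fix $C_0>1$ and let $N$ be large. A configuration $\xi=(R_i,\ep_i)_{i=1}^N$, with $R_i$ a frame at $p_i$, is {\it admissible} if, for all $i\neq j$,
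$$
{\rm dist}(p_i,p_j)>\frac1{C_0N}\,,\qquad\ep_i<2\ep_j\,,\qquad\frac{N^4}{C_0}<|\log\ep_i|<C_0N^4\,.
$$
Put $\ep=\ep_1$. A quantity is {\it negligible} if it is ${\mathcal O}(\ep^\alpha)$. Multiplying by a power of $N$ preserves this property, so polynomial losses in $N$ are harmless.

We take $\hat g$ as before on disjoint balls of radius comparable to $1/N$ about the $p_i$, and equal to $N^2g$ outside slightly larger balls. It has uniformly bounded geometry, and its volume and diameter are at most $N^C$. All Sobolev norms now refer to $\hat g$.

Let $x^{(j)}$ be the coordinates of $R_j$ and $\rho_j=\ep_j^{1/4}$. Set
$$
\eta_j=\eta\big(x^{(j)}/2\rho_j\big)\,,\qquad a_i=\ep_i^2u_{R_i}\,,\qquad\bar a_i=a_i\prod_{j\neq i}(1-\eta_j)\,.
$$
Define $\At=A_{R_i,\ep_i}$ on the ball $|x^{(i)}|\leq2\rho_i$, and $\At=\sum_i\bar a_i$ outside these balls. This is a connection on $V_{\sum\varsigma_i}$, where $\varsigma_i=\pm1$ is the orientation of $R_i$. Put
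\begin{equation}\label{Psi}
\Psi(\xi):=\sum_{i\neq j}\ep_i^2\ep_j^2\,K(R_i,R_j)+\sum_i\ep_i^4\big(\beta(p_i)\log\ep_i+\mu(p_i)\big)\,.
\end{equation}

\begin{lemma}\label{ansatz}
We have $k[\At]={\mathcal O}(\ep^{2+\alpha})$ and $E[\At]=NE_0-\frac12\Psi+{\mathcal O}(\ep^{4+\alpha})$.
\end{lemma}

\begin{proof}
At distance $r\geq\rho_i$ from $p_i$, and for $j\neq i$, we have $a_i={\mathcal O}(\ep^2r^{-2})$ and $a_j={\mathcal O}(N^C\ep^2r)$. In particular $\eta_ia_j={\mathcal O}(N^C\ep^{9/4})$. Together with Lemma~\ref{one}, this gives the bound on $k$.

The same bounds show that cutting $a_i$ off at the other points changes $E[A_{R_i,\ep_i}]$ by ${\mathcal O}(\ep^{4+\alpha})$. Terms of degree at least three that involve two different bubbles are also ${\mathcal O}(\ep^{4+\alpha})$.

The quadratic cross terms are $\sum_{i<j}\langle L\bar a_i,\bar a_j\rangle$. On the support of $\bar a_j$ we have $L\bar a_i=-\sum_{l\neq i}L(\eta_la_i)$. The terms with $l\neq j$ contribute ${\mathcal O}(N^C\ep^{9/2})$. The remaining one is
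$$
-\langle L(\eta_ja_i),a_j\rangle=-\ep_j^2S_{R_j}(a_i)=-\ep_i^2\ep_j^2K(R_j,R_i)\,.
$$
Now add Equation~\eqref{self} for each bubble.
\end{proof}

We next collect the directions in which $H:=H_\At$ is almost degenerate. Let $X=(X_1,\dots,X_N)$ be infinitesimal similarities with $X_1^{\rm rot}=0$; this condition removes the overall gauge rotation. View $X_i$ as a vector field in the coordinates $y$ at $p_i$, cut off at distance comparable to $1/N$. Define
$$
B(\phi,X):=\ext_\At\phi+\sum_i\iota_{X_i}F^\At\,.
$$

Cut $M$ along the spheres $|x^{(i)}|=\ep^{1/2}$ into $N$ {\it inner} regions and one {\it outer} region, enlarged so that they overlap in slabs of unit length. On an inner region, $\hat g$ and $\At$ differ negligibly from $\jy^{-2}|\ext y|^2$ and $\Ao$. On the outer region $\At$ is negligible. It follows that the operator $HB$ is negligible.

\begin{lemma}\label{B}
We have $\|\phi\|_{H^1}+|X|\leq N^C\|B(\phi,X)\|_{L^2}$.
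\end{lemma}

\begin{proof}
In this proof, ``small'' means at most $N^C\|B(\phi,X)\|_{L^2}+\ep^\alpha(\|\phi\|_{H^1}+|X|)$. By Equation~\eqref{rot} and the last statement of Lemma~\ref{nondeg}, $X_i'$ and $\phi+\phi_{X_i}$ are small on the $i$th core. Integrating along the neck, $\phi+\phi_{X_i}$ is small on the whole inner region. So $\phi$ is close to $\mp X_i^{\rm rot}$ on the $i$th overlap.

On the outer region, $\phi$ is close to a constant by the Poincar\'e inequality. Since $X_1^{\rm rot}=0$, this constant is small, and hence so is each $X_i^{\rm rot}$.
\end{proof}

The operator $B^*B$ is $\ext_\At^*\ext_\At$ up to a term of finite rank. By Lemma~\ref{B} and elliptic regularity, $(B^*B)^{-1}B^*$ and the orthogonal projection
$$
P:=1-B(B^*B)^{-1}B^*
$$
have norm at most $N^C$ on each Sobolev space. Let $\mathcal S$ be the range of $P$. Its elements are coclosed, and $(1-P)H$ is negligible.

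\begin{lemma}\label{linear}
For each $j\geq-m$, the map $PH:\mathcal S\cap H^{j+2m}\to\mathcal S\cap H^j$ has an inverse of norm at most $N^C$.
\end{lemma}

\begin{proof}
The operator $PH$ is symmetric on $\mathcal S$, and $H+(\ext_\At\ext_\At^*)^m$ is uniformly elliptic. So it suffices to show that $f:=\|Ha\|_{H^{-m}}\geq N^{-C}$ whenever $a\in\mathcal S$ and $\|a\|_{H^m}=1$. We may assume $f\leq1$. In this proof, ``small'' means at most $N^C(f^{1/2}+\ep^\alpha)$.

{\it Step 1: $\ext a$ is small in the middle of each neck.} On $\ep^{2/3}<|x|<\ep^{1/3}$, the operator $H$ differs negligibly from $L_0=(\ext^*\ext)^m$. For compactly supported $b$, Hardy's inequality gives
\begin{equation}\label{hardy}
\langle L_0b,b\rangle=\int_{\R^n}|\nabla^{m-1}\ext b|^2\geq C^{-1}\|\ext b\|^2_{H^{m-1}}\,.
\end{equation}
Divide the neck into slabs of unit length. Since $H^1(S^{n-1})=0$, on each slab we can write $a=\ext\phi+a'$ with $\|a'\|_{H^m}\leq C\|\ext a\|_{H^{m-1}}$ and $\|\phi\|_{H^{m+1}}\leq C$.

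Let $D_l$ be the squared $H^{m-1}$ norm of $\ext a$ on the central $2l+1$ slabs. Let $b$ equal $a$ on these slabs, and equal $\ext(\zeta\phi)+\zeta a'$ on the two adjacent ones, where $\zeta$ cuts off from $1$ to $0$. Testing $Ha$ against $b$ and using Equation~\eqref{hardy} gives
$$
D_l\leq C(D_{l+1}-D_l)+C(f+\ep^\alpha)\,.
$$
Iterating over a number of slabs proportional to $|\log\ep|$ gives $D_0\leq C(f+\ep^\alpha)$.

{\it Step 2: cutting.} On each central slab, $a'$ is therefore small. Subtract $\ext_\At(\zeta\phi)$ from $a$, where now $\zeta$ is supported in the slab and equals $1$ on its middle part. What remains is small on that middle part. So modulo the range of $B$ and a small error,
$$
a=a^{(0)}+\sum_{i=1}^Na^{(i)}\,.
$$
Here $a^{(0)}$ is supported in the outer region and $a^{(i)}$ in the $i$th inner region. Their supports are separated by subslabs $\Sigma_i$ of a fixed length.

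Since $H$ is local, $La^{(0)}$ and $\Ho a^{(i)}$ are small in $H^{-m}$. By Hardy's inequality, they are also small in $H^{-m}(M,g)$ and $H^{-m}(S^n)$ respectively. Regularity of $c$ and Lemma~\ref{nondeg} now give, up to small errors in $H^m$,
$$
a^{(0)}=\ext\phi_0\,,\qquad a^{(i)}=\ext_{\Ao}\phi_i+\iota_{X_i}\Fo\,.
$$
On their respective regions, $\phi_0$, $\phi_i$ and $X_i$ have norm at most $N^C$.

{\it Step 3: patching.} On $\Sigma_i$ the forms $a^{(0)}$ and $a^{(i)}$ vanish, while $\Ao$ and $\iota_{X_i}\Fo$ are negligible. So $\phi_0$ and $\phi_i$ are constant there, up to small errors.

Add a constant to $\phi_0$ so that the two constants agree on $\Sigma_1$. For $i\neq1$, add a rotation to $X_i$ and subtract the corresponding section~\eqref{rot} from $\phi_i$, so that the constants agree on $\Sigma_i$. The sections now patch to a global one. Thus $a$ lies within a small distance of the range of $B$.

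Applying $P$ shows that $1=\|a\|_{H^m}$ is small. Hence $f\geq N^{-C}$.
\end{proof}

\begin{theorem}\label{reduction}
For large $N$ there are smooth connections $A_\xi$, indexed by the admissible configurations, with $A_\xi-\At$ negligible and with the following properties. The function $\Phi(\xi):=E[A_\xi]$ is smooth, and
\begin{equation}\label{Phi}
\Phi=NE_0-\tfrac12\Psi+{\mathcal O}(\ep^{4+\alpha})\,.
\end{equation}
The error bound also holds for three derivatives in the variables $R_i$ and $\log\ep_i$. If $\xi$ is a critical point of $\Phi$, then $k[A_\xi]=0$.
\end{theorem}

\begin{proof}
The current $k[\At+a]$ is a differential polynomial in $a$ with uniformly bounded coefficients. We work in a Sobolev space of high order. By Lemmas~\ref{ansatz} and~\ref{linear}, the contraction principle gives a unique small $a\in\mathcal S$ with $Pk[\At+a]=0$, and $a={\mathcal O}(\ep^{2+\alpha})$. It is smooth by elliptic regularity. Put $A_\xi=\At+a$. Then $E[A_\xi]-E[\At]={\mathcal O}(\ep^{4+\alpha})$, which gives Equation~\eqref{Phi} without derivatives.

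To differentiate in $\xi$, we make the bubbles stand still. For $\xi$ near $\xi_0$, choose diffeomorphisms $\psi_\xi$ supported in balls of radius comparable to $1/N$ about the $p_i$. On smaller balls, require them to carry the coordinates $y$ of $\xi_0$ to those of $\xi$. They lift to the bundles.

The pullbacks of $\hat g$, $\At$ and $B$ live on a fixed bundle. By their explicit formulas, their $\xi$-derivatives of each order are bounded by a power of $N$, and the first derivatives of $\psi_\xi^*\At$ are negligible. The polynomial bounds pass to $P$, to $\psi_\xi^*a$ and to $\Phi$. They also hold for $\Psi$.

For a function $F$ on an interval of length $N^{-C}$, we have the interpolation inequality
$$
\|F^{(j)}\|_\infty\leq N^{C'}\|F\|_\infty^{1-j/J}\|F\|_{C^J}^{j/J}\,.
$$
Apply it along lines in parameter space, with $J$ large. This gives the differentiated form of Equation~\eqref{Phi}. It also shows that the first derivatives of $\psi_\xi^*a$ are negligible.

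Now let $\xi$ be critical and put $k=k[A_\xi]$. Each $X$ in the domain of $B$ determines a variation of $\xi$ that moves, dilates and rotates the bubbles. By the previous paragraph, the induced variation of $A_\xi$ is $-\sum\iota_{X_i}F^\At$, up to a gauge direction and a negligible error.

The current $k$ annihilates these variations, and also every $\ext_{A_\xi}\phi$. So it annihilates the range of an operator $B'$ with $B'-B$ negligible. But $Pk=0$ means that $k=B(\phi,X)$ for some $(\phi,X)$. By Lemma~\ref{B},
$$
\|k\|_{L^2}^2=\big\langle k,(B-B')(\phi,X)\big\rangle\leq\ep^\alpha N^C\|k\|^2_{L^2}\,.
$$
Hence $k=0$.
\end{proof}

\section{Stringing the Necklace}\label{stringing}

We now assume the hypotheses of Theorem~\ref{necklace}, and choose $g=g_W$ near $\gamma$. There $|W|=1$. Since $n<16$, Equation~\eqref{beta} shows that $\beta$ is a {\it positive constant} near $\gamma$. This is the only place where the upper bound on $n$ is used.

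The orientations of the bubbles are controlled by an elementary fact. On $SO(n)$, the maximum of $\chi$ is $\chi_+=\frac12n(n-1)$, attained at the identity. If $\det Q=-1$, then $Q$ has eigenvalues $1$, $-1$ and $e^{\pm i\theta_j}$, and
$$
\chi(Q)=4\sum_{j<l}\cos\theta_j\cos\theta_l+\tfrac n2-2\;\leq\;\chi_-:=\tfrac12(n-1)(n-4)\,.
$$
Equality holds for reflections, and $\chi_->0$. So by Equation~\eqref{K}, all pairs of bubbles on a line can attract maximally at once. Since $\chi_\pm-\chi$ is smooth and non-negative, we also have
\begin{equation}\label{grad}
|\nabla\chi|^2\leq C(\chi_\pm-\chi)
\end{equation}
on the respective components of $O(n)$.

Take the signs $\varsigma_i$ to be all $+1$, all $-1$, or, for even $N$, equal to $(-1)^i$. These choices give the bundles $V_N$, $V_{-N}$ and $V_0$. Put $\chi_k=\chi_+$ if $\varsigma_i\varsigma_{i+k}=-1$, and $\chi_k=\chi_-$ otherwise. Set
$$
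\Lambda:=2\sum_{k\geq1}\chi_kk^{-4}\,,\qquad h:=\ell/N\,.
$$
Indices are taken modulo $N$, and $\avg$ denotes the mean over $i$.

Use a periodic orthonormal normal frame to define Fermi coordinates $(s,V)\in\R/\ell\mathbb Z\times\R^{n-1}$ about $\gamma$. Write the index form of $\gamma$ as $\int\mathfrak j(s;V,V')\,\ext s$. Let $V_1,\dots,V_\nu$ be a basis of eigenfields for its negative eigenvalues, and put $V^b=\sum b_lV_l$ for $b\in\R^\nu$. By non-degeneracy, the index form is positive definite on the $L^2$-orthogonal complement of these fields.

We parametrize configurations by $\lambda\in\R$ and two groups of variables,
$$
Y=(w,e,b)\,,\qquad Z=(\sigma,v,O)\,.
$$
\begin{itemize}
\item The scales are $\ep_i^2=e^\lambda\tau_i$. Here $\tau_i=(1+w_i)/(1+\avg w^2)^{1/2}$ and $\avg w=0$.
\item The point $p_i$ has coordinates $\big(s_i,\,v_i+V^b(s_i)\big)$, with $s_i=\sigma+h(i+u_i)$. Here $\sigma\in\R/\ell\mathbb Z$, $\avg u=0$ and $e_i=u_{i+1}-u_i$. We require $\avg\langle v_i,V_l(\sigma+ih)\rangle=0$ for each $l$.
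\item The frames are $R_i={\sf E}(s_i,v_i,b)\,O_i$, with $O_i\in O(n)$ and $\det O_i=\varsigma_i$. Here ${\sf E}$ is a smooth positive frame at $p_i$. When $v_i=0$, its first vector is the unit tangent of the curve $s\mapsto(s,V^b(s))$.
\end{itemize}
These are local coordinates on the space of configurations. We use the norm $\|Y\|^2=\avg(w^2+e^2)+|b|^2$, so that the supremum norm of $Y$ is at most $N^{1/2}\|Y\|$. Equation~\eqref{Psi} becomes
\begin{equation}\label{F}
\Psi=\kappa Nh^{-4}e^{2\lambda}\big(\mathcal F(Y,Z)+\vartheta\lambda\big)\,,\qquad\vartheta:=\frac{\beta h^4}{2\kappa}\,,
\end{equation}
where
$$
\mathcal F=\frac{h^4}{\kappa N}\Big(\sum_{i\neq j}\tau_i\tau_jK(R_i,R_j)+\sum_i\tau_i^2\big(\tfrac12\beta\log\tau_i+\mu(p_i)\big)\Big)\,.
$$

Call the pair $(i,i+k)$ {\it near} if $1\leq k\leq\theta N$, where $\theta>0$ is small and fixed. For a near pair, let $Q_{ik}$ be the matrix $R_i^{-1}I\,\Pi R_{i+k}$ of Equation~\eqref{K}, and let $D_{ik}=\chi_k-\chi(Q_{ik})\geq0$. Define
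$$
\mathfrak m(Z):=\avg\Big(|v_i|^2+h^{-2}|v_{i+1}-v_i|^2+\sum_{k\leq\theta N}k^{-4}D_{ik}\big|_{Y=0}\Big)\,.
$$

\begin{lemma}\label{chain}
Fix $C_1$ and let $\mathcal Z=\{\mathfrak m\leq C_1h^2\}$. The following hold uniformly for $Z\in\mathcal Z$ as $N\to\infty$.
\begin{enumerate}[(a)]
\item For $\|Y\|\leq h^{3/4}$ we have $\partial_Y^2\mathcal F=\mathcal H+o(1)$. Here $\mathcal H$ is independent of $(Y,Z)$, and its inverse is bounded independently of $N$.
\item $\partial_Y\mathcal F(0,Z)={\mathcal O}(h^{3/2})$.
\item $\mathcal F(0,Z)\leq\Lambda-C^{-1}\mathfrak m(Z)+Ch^2$.
\end{enumerate}
Moreover there is a point $Z_0$ with $\mathfrak m(Z_0)\leq Ch^2$ and $\mathcal F(0,Z_0)\geq\Lambda-Ch^2$. The constant $C$ is independent of $C_1$.
\end{lemma}

\begin{proof}
For a near pair, let $\bar e_{ik}$ be the mean of $e_i,\dots,e_{i+k-1}$. Put
$$
\Delta=s_{i+k}-s_i=kh(1+\bar e_{ik})\,,\qquad\pi_{ik}=(v_{i+k}-v_i)/\Delta\,.
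$$
On $\mathcal Z$, the sequences $v_i$ and $\pi_{ik}$ are ${\mathcal O}(h)$ in mean square and ${\mathcal O}(h^{1/2})$ uniformly.

The distance between $(s,V)$ and $(s+\Delta,V+\Delta\dot V)$ is $\Delta\varrho$, where $\varrho$ is smooth in $(s,\Delta,V,\dot V)$ up to $\Delta=0$. Because $\gamma$ is a geodesic,
\begin{equation}\label{dist}
\varrho=1+\tfrac12\,\mathfrak j(s;V,\dot V)+{\mathcal O}\big(\Delta(|V|+|\dot V|)^2+(|V|+|\dot V|)^3\big)\,.
\end{equation}
Likewise $Q_{ik}=O_i^{-1}{\sf M}\,O_{i+k}$, where ${\sf M}$ is a smooth function of $(s_i,\Delta,v_i,\pi_{ik},b)$. It equals $I_0:={\rm diag}(-1,1,\dots,1)$ when $\Delta$, $v_i$ and $\pi_{ik}$ all vanish, for every $s_i$ and $b$.

By Equation~\eqref{K},
\begin{equation}\label{mainsum}
\mathcal F=\avg\sum_{k\leq\theta N}2k^{-4}\,\tau_i\tau_{i+k}\,(1+\bar e_{ik})^{-4}\varrho^{-4}\chi(Q_{ik})+{\mathcal O}(h^2)\,.
\end{equation}
The error contains the self-energy terms, the error in Equation~\eqref{K}, and the pairs that are not near. The latter stay a fixed distance apart because $\gamma$ is simple. The bound ${\mathcal O}(h^2)$ also holds for two $Y$-derivatives, measured in the supremum norm. So in the norm $\|\cdot\|$, the error has gradient ${\mathcal O}(h^{3/2})$ and Hessian ${\mathcal O}(h)$.

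(a) Consider a variation $\dot Y$. The induced variations of $w_i$, $\bar e_{ik}$, $s_i$ and $b$ have mean square at most $C\|\dot Y\|^2$. So the $k$th term of Equation~\eqref{mainsum} has Hessian bounded by $Ck^{-4}$.

Fix $k$. Then $\Delta$, $v_i$, $\pi_{ik}$, $D_{ik}$ and the supremum norm of $Y$ tend to zero uniformly. So do the $Y$-derivatives of ${\sf M}$. We may therefore replace $\chi(Q_{ik})$ by $\chi_k$ and use Equation~\eqref{dist} with $v=0$.

By dominated convergence, $\mathcal H$ is block diagonal. Its $b$-block is a non-zero multiple of the index form on the span of the $V_l$. Its $(w,e)$-block is the Hessian of
$$
\sum_{k\geq1}2\chi_kk^{-4}\avg\Big(-\tfrac12(w_{i+k}-w_i)^2-4(w_i+w_{i+k})\,\bar e_{ik}+10\,\bar e_{ik}^{\,2}\Big)\,.
$$
The discrete Fourier transform turns this into the Hermitian matrices
$$
\begin{pmatrix}-{\sf a}(q)&{\sf b}(q)\\ \overline{{\sf b}(q)}&{\sf c}(q)\end{pmatrix},
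$$
which are continuous in the frequency $q\in\R/2\pi\mathbb Z$. We have ${\sf c}>0$ everywhere and ${\sf a}(q)=2\sum\chi_kk^{-4}(1-\cos kq)>0$ for $q\neq0$. Also ${\sf b}(0)\neq0$. So the determinant is negative for every $q$, and hence bounded away from zero.

(b) At $Y=0$, put $\omega_{ik}=|v_i|+|\pi_{ik}|+kh+D_{ik}^{1/2}$. Then
$$
\avg\sum_kk^{-4}\omega_{ik}^2={\mathcal O}(h^2)\,.
$$
Differentiate the $(i,k)$ term of Equation~\eqref{mainsum}, using Equations~\eqref{grad} and~\eqref{dist}. Up to $Ck^{-4}\omega_{ik}^2$ times the supremum norm of $\dot Y$, the result is $2\chi_kk^{-4}$ times
$$
\dot w_i+\dot w_{i+k}-4\dot{\bar e}_{ik}-4\,\mathfrak j\big(s_i;(v_i,\pi_{ik}),(V^{\dot b},(V^{\dot b})')\big)\,,
$$
where $\mathfrak j$ has been polarized. The first three terms have mean zero.

Sum the last term by parts. Its mean becomes a multiple of the mean of $v_i$ paired with the Jacobi operator applied to $V^{\dot b}$, plus ${\mathcal O}(kh^2|\dot b|)$. The pairing vanishes by the constraint on $v$. Altogether the derivative is ${\mathcal O}(h^2N^{1/2})\|\dot Y\|$.

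(c) Put $\mathcal I_k(v)=\avg\mathfrak j(s_i;v_i,\pi_{ik})$. Equations~\eqref{dist} and~\eqref{mainsum} give
$$
\mathcal F(0,Z)\leq\Lambda-\avg\sum_kk^{-4}D_{ik}-4\sum_k\chi_kk^{-4}\,\mathcal I_k(v)+Ch^2\,.
$$
The terms that depend on $C_1$ are $o(h^2)$ and have been absorbed. It remains to show that
$$
\sum_k\chi_kk^{-4}\,\mathcal I_k(v)\geq C^{-1}\avg\big(|v_i|^2+|\pi_{i1}|^2\big)\,.
$$
Suppose not. Then there is a sequence with $N\to\infty$, with the mean on the right equal to $1$, and with the left side at most $o(1)$. Along a subsequence, the piecewise linear interpolants of $v$ converge uniformly, and weakly in $H^1$, to a field $v_\infty$ orthogonal to the $V_l$.

The $\mathcal I_k$ are uniformly bounded. For each $k$, their lower limit is at least $1/\ell$ times the index form of $v_\infty$. So $v_\infty=0$. But then $\mathcal I_1\to1$, while the other $\mathcal I_k$ have non-negative lower limits. This is a contradiction.

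For $Z_0$, take $v=0$, with $O_i=1$ if $\varsigma_i=1$ and $O_i=I_0$ otherwise. Then each $Q_{ik}$ is within ${\mathcal O}(kh)$ of $1$ or of $I_0$. So $D_{ik}={\mathcal O}(k^2h^2)$, and both bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{necklace}]
Restrict to $\|Y\|\leq h^{3/4}$, to $Z$ near $\mathcal Z$, and to $-2\Lambda<\vartheta\lambda<-\Lambda/2$. These configurations are admissible for a suitable $C_0$. By Theorem~\ref{reduction} it suffices to find a critical point of $\Phi$. We eliminate $\lambda$, then $Y$, and then maximize over $Z$.

By Equations~\eqref{Phi} and~\eqref{F},
$$
\Phi-NE_0=-\tfrac12\kappa Nh^{-4}e^{2\lambda}\big(\mathcal F+\vartheta\lambda+{\sf r}\big)\,,
$$
where ${\sf r}$ is negligible together with three derivatives, and $\mathcal F=\Lambda+o(1)$. So $\partial_\lambda\Phi=0$ has a unique solution, which equals $-\mathcal F/\vartheta-\frac12$ up to a negligible error. At this solution, $\Phi-NE_0$ is a positive constant times $\exp(-2\mathcal F^\sharp/\vartheta)$, where $\mathcal F^\sharp-\mathcal F$ is negligible in $C^2$. We thus need a critical point of $\mathcal F^\sharp(Y,Z)$. Lemma~\ref{chain} applies to $\mathcal F^\sharp$ unchanged.

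By parts (a) and (b) of that lemma, $\partial_Y\mathcal F^\sharp=0$ has a unique solution $Y(Z)$ in our ball. It is smooth in $Z$, it is ${\mathcal O}(h^{3/2})$, and
$$
\mathcal F^\sharp(Y(Z),Z)=\mathcal F(0,Z)+{\mathcal O}(h^3)\,.
$$
Choose $C_1$ large compared with the constant $C$ of the lemma. By part (c), this function is larger at $Z_0$ than at any point where $\mathfrak m=C_1h^2$. So its maximum over the compact set $\mathcal Z$ is attained in the interior. This gives a critical point $\xi$ of $\Phi$, and $k[A_\xi]=0$.

On each core, $A_\xi$ is negligibly close to $\Ao$, whose curvature spans $\mathfrak{so}(n)$ at every point. So the holonomy is $SO(n)$.

The measure $|F|^{n/2}\ext{\rm Vol}$ is conformally invariant. Each bubble contributes the same mass, up to a negligible error. The points $p_i$ become equally spaced along $\gamma$, since $Y$ and $v$ tend to zero. This proves the convergence of measures.

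Finally,
$$
\log\ep_i\sim\tfrac12\lambda\sim-\frac{\kappa\Lambda}{\beta h^4}\,.
$$
For constant signs, $\Lambda=(n-1)(n-4)\pi^4/90$. Equation~\eqref{beta} then gives Equation~\eqref{scale}.
\end{proof}

\section{Generic Conformal Structures}\label{generic}

It remains to show that the hypotheses of Theorem~\ref{necklace} hold generically.

\begin{lemma}\label{geodesic}
Let $M^n$ be closed with $n\geq6$. Consider the conformal structures for which $W$ vanishes nowhere and $g_W$ has a simple, non-degenerate closed geodesic. They form an open dense set.
\end{lemma}

\begin{proof}
Openness is clear. The equation $W=0$ defines a submanifold of codimension greater than $n$ in the 2-jets of metrics. By Thom transversality we may assume that $W$ vanishes nowhere.

We first show that $g_W$ can be adjusted along a curve. Let $\gamma$ be an embedded curve with normal coordinates $V^\mu$, and let $j\in\{1,2\}$. Add to $g$ a symmetric tensor $\dot g$ that is homogeneous of degree $j+2$ in $V$ near $\gamma$. Up to terms of order $j+1$, this multiplies $g_W$ by $1+f$, where $f$ is a non-zero multiple of
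$$
W^{\mu a\nu b}\,\partial_\mu\partial_\nu\dot g_{ab}\,.
$$
Every 2-plane contains a normal vector and $W\neq0$. So for a suitable choice of the tensor part of $\dot g$, this is a non-zero constant coefficient operator on each normal space. Such an operator maps homogeneous polynomials of degree $j+2$ onto those of degree $j$. We can therefore prescribe any $f$ of degree $j$ along $\gamma$, with $\dot g$ linear in $f$.

By the theorem of Lyusternik and Fet~\cite{LF}, $g_W$ has a closed geodesic, which we take to be prime. It has finitely many self-intersections, and at each one the strands have distinct tangent lines. Near each of them, replace the strands by nearby disjoint geodesic segments, and rejoin these to the curve away from the crossings. The new curve is simple. Its geodesic curvature is $C^\infty$-small and is supported away from the crossings. A small perturbation with $j=1$ makes it a geodesic.

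A perturbation with $j=2$ and $f=t|V|^2$ then shifts the Jacobi operator by a non-zero multiple of $t$. So the geodesic is non-degenerate for all small $t\neq0$.
\end{proof}

\begin{lemma}\label{regular}
Let $M^n$ be closed, with $n\geq6$ even and $b_1(M)=0$. Then the regular conformal structures form an open dense set.
\end{lemma}

\begin{proof}
Regularity is equivalent to invertibility of $\mathcal L$, so it is open. Any open set of metrics contains a metric $g$ near which $\dim\ker\mathcal L$ is constant. Suppose that this dimension is positive, and take $0\neq a\in\ker\mathcal L$. Then $F=\ext a\neq0$, since $b_1(M)=0$.

Expand $L_{g+t\dot g}=L+tL_1+t^2L_2+\cdots$. The kernel persists smoothly in $t$, so second order perturbation theory gives
\begin{equation}\label{persist}
\langle L_2a,a\rangle-\langle\mathcal L^{-1}L_1a,L_1a\rangle=0\,,
\end{equation}
where $\mathcal L^{-1}$ is the generalized inverse.

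Choose a point where $F\neq0$. Take coordinates that are orthonormal there, with $F=\sum f_j\,\ext x^{2j-1}\wedge\ext x^{2j}$ at that point and $f_1\neq0$. Let $\dot g=2\psi(x)\cos(\omega x^n)\,T$, with $T$ constant and $\psi$ a bump function. Divide Equation~\eqref{persist} by $\omega^{n-4}$, let $\omega\to\infty$, and then shrink the support of $\psi$.

By the symbol calculus, we obtain $\mathcal P(T,F)=0$ for a universal expression $\mathcal P$, quadratic in each argument. Being universal, it can be computed on a flat torus. Up to a constant factor, it is the $t^2$-coefficient of the critical value of the abelian energy on the class of the constant form $F$, for the metric $\delta+2t\cos(x^n)T$.

Take
$$
T^+={\rm diag}(1,1,-1,-1,0,\dots,0)\,,\qquad T^-={\rm diag}(1,-1,1,-1,0,\dots,0)\,,
$$
and write $e^{ab}=\ext x^a\wedge\ext x^b$. Reflections in the coordinates $x^{2j-1}$ remove the cross terms in $F$. Permutations of $x^1,\dots,x^4$ then give
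$$
\mathcal P(T^+,F)-\mathcal P(T^-,F)=\tfrac12(f_1^2+f_2^2)\,\mathcal D\,,
$$
where
$$
\mathcal D:=\mathcal P(T^+,e^{12})+\mathcal P(T^+,e^{34})-2\mathcal P(T^+,e^{13})\,.
$$
We reach a contradiction by showing that $\mathcal D\neq0$.

For $T^+$, the Poincar\'e--Einstein metric is $z^{-2}(\ext z^2+g_z)$. By symmetry $g_z$ is diagonal and depends only on $z$ and $x^n$, with $g_z^{11}=g_z^{22}$ and $g_z^{33}=g_z^{44}$. The forms $e^{12}$, $e^{34}$ and $e^{13}$ solve the bulk Maxwell equations. By Theorem~\ref{energy}, $\mathcal D$ is a non-zero multiple of the coefficient of $t^2z^{n-4}$ in
$$
\int\big(g_z^{11}-g_z^{33}\big)^2\,\ext{\rm Vol}(g_z)\,.
$$
To first order, $g_z=\delta+2t\varphi(z)\cos(x^n)T^+$, where $\varphi''-(n-1)\varphi'/z-\varphi=0$ and $\varphi(0)=1$. So $\mathcal D$ is a non-zero multiple of the coefficient of $z^{n-4}$ in $\varphi^2$.

For $2j<n$, the coefficients $\varphi_j$ of $z^{2j}$ obey $2j(2j-n)\varphi_j=\varphi_{j-1}$, so they alternate in sign. All contributions to the coefficient of $z^{n-4}$ in $\varphi^2$ therefore have the same sign. Hence $\mathcal D\neq0$.
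\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Intersect the open dense sets of Lemmas~\ref{geodesic} and~\ref{regular}, and apply Theorem~\ref{necklace}. This gives part (a). It also gives a solution on $V_0$ for each large even $N$. The gauge invariant quantity $\int|F|^{n/2}$ tends to infinity with $N$, so infinitely many of these solutions are inequivalent.
\end{proof}

\subsection{Examples}

The conformal Yang--Mills condition depends only on the induced connection on the adjoint bundle. Our solutions therefore lift to the spin group.

\begin{example}
Let $M=S^6$, so that ${\rm Spin}(6)=SU(4)$. The $SU(4)$-bundles over $S^6$ are classified by $\pi_5(SU(4))=\mathbb Z$, and they are the pullbacks of the half-spin bundle. Theorem~\ref{main} shows that, for a generic conformal structure on $S^6$, all but finitely many $SU(4)$-bundles carry an irreducible conformal Yang--Mills connection. The trivial bundle carries infinitely many. By Equation~\eqref{scale}, the solution with $c_3=\pm2N$ has bubbles of scale $\exp\big(-(16\pi^4+o(1))(N/\ell)^4\big)$.
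\end{example}

\begin{remark}
Sections~\ref{bubbles} and~\ref{gluing} are valid for every even $n\geq6$. In dimension sixteen the logarithmic self-energy vanishes identically. For $n\geq18$ it has the opposite sign, so a balanced necklace would need bubbles that repel. We leave existence in these dimensions open.
\end{remark}

\end{document}
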